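\documentclass{amsart}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Pseudoconvex boundaries embed into algebraic models]
{All real analytic pseudoconvex boundaries are $\cC^k$-embeddable into algebraic models}
\author{Claude}
\date{Autonomous unpublished manuscript}


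\begin{abstract}
We prove that every bounded pseudoconvex domain with real analytic boundary in $\C^n$ has, for every finite $k$, a defining function $|f|^2-|g|^2$, where $f$ and $g$ are holomorphic maps into a finite dimensional space which are of class $\cC^k$ up to the boundary. Hence its boundary has a transverse CR embedding of class $\cC^k$ into a real hyperquadric. More generally, the smooth functions on a real analytic hypersurface are locally finite sums of products of $\cC^k$ CR functions and their conjugates if and only if the hypersurface is pseudoconvex and of finite type.
\end{abstract}

\maketitle

\section*{INTRODUCTION}
A {\it hyperquadric} is a real hypersurface $\Im w=|Z|^2-|Z'|^2$ in $\C^N\times\C^{N'}\times\C$. A CR map $F\colon M\to M'$ between generic submanifolds of the same codimension is {\it transverse} if it induces isomorphisms $TM/T^\C M\to TM'/T^\C M'$. A real analytic hypersurface is of {\it finite type} at a point if no complex curve through that point lies in it. A compact real analytic hypersurface in $\C^n$ is of finite type everywhere [7].

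Webster [23] embedded every Levi nondegenerate real algebraic hypersurface holomorphically into a hyperquadric. Most real analytic hypersurfaces cannot be embedded into a sphere (Forstneri\v c [12], Faran [11]), nor into any algebraic hypersurface, even formally (Forstneri\v c [13]). Explicit obstructions were found by Zaitsev [24] and by Kossovskiy and Xiao [18]. Problem 2.4 of [13] asks what happens for CR embeddings of finite smoothness, and in particular whether every real analytic strongly pseudoconvex hypersurface has a local $\cC^1$ embedding into an algebraic model.

With less boundary regularity, strongly pseudoconvex domains embed properly into balls (L\o w [19], Forstneri\v c [12]), and real analytic pseudoconvex domains in $\C^2$ map properly into a ball (Noell and Stens\o nes [21]). This breaks down for weakly pseudoconvex domains in higher dimensions. Edigarian [10] recently found, for every $n\ge4$, a bounded pseudoconvex domain with real algebraic boundary in $\C^n$ which has no proper holomorphic map into any bounded convex domain.

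The purpose of this paper is to show that {\em the boundary of every bounded real analytic pseudoconvex domain, in any dimension and with arbitrary Levi degeneracies, has a transverse CR embedding of class $\cC^k$ into a hyperquadric for every finite $k$} (theorem 1.2). Thus the obstruction of [13] disappears as soon as one gives up infinite smoothness. This follows from a linear statement, reminiscent of Kolmogorov's superposition theorem [17], which characterizes the pseudoconvex hypersurfaces of finite type (theorem 1.3 and corollary 1.4). We also determine, in every CR dimension and codimension, whether a typical germ has a $\cC^k$ embedding into an algebraic model (corollary 1.5).

Our proof adds corrections of increasing frequency, as in Nash [20], and groups them into finitely many well separated families, as in [12] and [19]. The interaction of different frequencies is removed by Taylor expansion, an idea taken from Bony's paraproduct [4]. The main difficulty is that weakly pseudoconvex points need not have holomorphic peak functions [10]. We therefore work on one stratum at a time, in the spirit of Diederich and Forn\ae ss [7] and Catlin [5], with holomorphic functions which are localized along the stratum but may be polynomially large elsewhere. They are obtained from a convex normal form along an arbitrary submanifold of the boundary (proposition 3.1).

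\section{The main result}
Let $\Omega\subset\C^n$, $n\ge2$, be a bounded domain with $\cC^\infty$ boundary. Let $\cA^k$ be the space of functions in $\cC^k(\overline\Omega)$ which are holomorphic in $\Omega$. For a compact set $K\subset b\Omega$ let $\cI^k(K)$ be the space of functions in $\cC^k(\overline\Omega)$ whose derivatives of order $\le k$ vanish on $K$. For a finite set $G\subset\cA^k$ put
$$
  \cV^k(G)=\Big\{\sum_{g\in G}\big(f_g\,\bar g+g\,\bar h_g\big)\colon f_g,h_g\in\cA^k\Big\}.
$$

\begin{definition}
A generic CR manifold is {\it $\cC^k$-embeddable into an algebraic model} if it has a transverse CR embedding of class $\cC^k$ into a generic real algebraic CR manifold of the same codimension.
\end{definition}

\begin{theorem}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with real analytic boundary and let $1\le k<\infty$. There are $N$ and $f,g\in(\cA^k)^N$ such that $|f|^2-|g|^2$ is a defining function of $\Omega$. It can be chosen to agree to order $k$ along $b\Omega$ with any given smooth defining function. Consequently
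$$
   z\mapsto (Z,Z',w)=\big((z,f(z)),\,(z,g(z)),\,0\big)
$$
is a $\cC^k$ embedding of $\overline\Omega$ which maps $\Omega$ properly and holomorphically into the domain $\{\Im w>|Z|^2-|Z'|^2\}$, and maps $b\Omega$ transversely into the hyperquadric bounding it.
\end{theorem}

\begin{theorem}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with $\cC^\infty$ boundary. Let $K\subset b\Omega$ be a compact subanalytic set near which $b\Omega$ is real analytic and of finite type. For every $k$ there are $R\ge k$ and a finite set $G\subset\cA^k$ such that
$$
    \cC^R(\overline\Omega)\subset \cV^k(G)+\cI^k(K).
$$
The two summands of $\phi\in\cC^R(\overline\Omega)$ can be chosen with $\cC^k$ norms at most $C\|\phi\|_{\cC^R}$.
\end{theorem}

Theorem 1.3 is proved in sections 2--5. We first draw its consequences.

\begin{proof}[Proof of theorem 1.2]
Let $\rho$ be a smooth defining function and take $K=b\Omega$. Choose a real polynomial $P$ close to $\rho$ in $\cC^R(\overline\Omega)$. Then $\rho-P=\phi_1+\phi_2$, where $\phi_1\in\cV^k(G)$ and $\phi_2\in\cI^k(b\Omega)$ is so small in $\cC^1$ that $|\phi_2|\le|\rho|/2$. Hence $\rho-\Re\phi_2=P+\Re\phi_1$ is a defining function. It has the required form because $4\Re(f\bar g)=|f+g|^2-|f-g|^2$.
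\end{proof}

\begin{corollary}
For a germ $(M,p)$ of a real analytic hypersurface in $\C^n$ the following are equivalent.
\begin{itemize}
\item[(a)] $M$ is of finite type at $p$ and pseudoconvex from one side near $p$.
\item[(b)] For every finite $k$, every germ of a smooth function on $(M,p)$ is a finite sum $\sum f_\nu\bar g_\nu$ with CR functions $f_\nu,g_\nu$ of class $\cC^k$.
\item[(c)] The same holds for $k=0$.
\end{itemize}
If {\rm (a)} holds, then every germ at $p$ of a smooth generic submanifold of $\C^n$ contained in $M$, including $M$ itself, is $\cC^k$-embeddable into an algebraic model for all finite $k\ge1$.
\end{corollary}

\begin{proof}
Under (a), a neighborhood of $p$ in $M$ lies in the boundary of a smoothly bounded pseudoconvex domain ([1], [2]), so theorem 1.3 gives (b). If a generic submanifold of $M$ is defined by $\rho_1=\dots=\rho_d=0$, we write $\rho_j=|f^j|^2-|g^j|^2$ to order $k$ along $M$ and obtain a transverse embedding into a product of $d$ hyperquadrics.

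Clearly (b) implies (c). Assume (c). A sum $\sum f_\nu\bar g_\nu$ is real analytic on every nonsingular complex curve in $M$, so $M$ is of finite type at $p$. By Tr\'epreau's theorem [22], CR functions then extend to a fixed side of $M$ near $p$. If $M$ were pseudoconvex from neither side, Lewy's theorem would extend them to the other side at points arbitrarily close to $p$. Every sum $\sum f_\nu\bar g_\nu$ would be real analytic near some point of $M$, contradicting (c).
\end{proof}

As in [13], let $\mathcal R^t$ be the Banach space of power series defining germs $v=r(x,y,u)$ of fixed CR dimension $m\ge1$ and codimension $d\ge1$. Let $\mathcal R^t_+$ be the set of germs for which some linear combination of the components of the Levi form at $0$ is definite. Let $\mathcal R^t_-$ be the set for which no nontrivial combination is semidefinite. Both sets are open, and their union is dense.

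\begin{corollary}
Every germ in $\mathcal R^t_+$ is $\cC^k$-embeddable into an algebraic model for all finite $k\ge1$. The germs in $\mathcal R^t_-$ which are $\cC^1$-embeddable into an algebraic model form a set of the first category.
\end{corollary}

\begin{proof}
A germ in $\mathcal R^t_+$ lies in a real analytic strongly pseudoconvex hypersurface, so corollary 1.4 applies. On a germ in $\mathcal R^t_-$ all $\cC^1$ CR functions extend holomorphically to a full neighborhood [3], so Theorem 1.2 of [13] applies.
\end{proof}

\section{The Siegel domain}
Write the points of $\C^{1+m}$, $m\ge0$, as $X=(W,U)$, and put $\sigma=\Re W+|U|^2$ and $\mathbf H=\{\sigma=0\}$. For $a\in\mathbf H$ the Heisenberg translation
$$
   \tau_a(X)=\big(W-W_a+2\langle U-U_a,U_a\rangle,\ U-U_a\big)
$$
preserves $\sigma$ and sends $a$ to $0$.

\begin{lemma}
For every $\ell$ there is $N$ with the following property. For each $\Xi\in\cC^\infty_c(\C^{1+m})$ there are holomorphic functions $F_\nu,G_\nu$ $(\nu\le N)$ on $\{\sigma<0\}$, of class $\cC^\ell$ up to $\mathbf H$, such that $\Xi-\sum F_\nu\overline G_\nu$ vanishes to order $\ell$ on $\mathbf H$. Their derivatives of order $\le\ell$ are bounded by $C(1+|X|)^C$, uniformly for $\Xi$ in bounded subsets of $\cC_c^\infty$.
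\end{lemma}

\begin{proof}
Put $s=2\ell+1$ and $r=2s+1$. For a large number $L$ let $\delta(W,U)=(L^2W,LU)$ and $X_{a,j}=\delta^j\circ\tau_a$. Let $\|E\|_j$ be the supremum over $a\in\mathbf H$ of the $\cC^r$ norm of $E\circ X_{a,j}^{-1}$ on the unit ball. Let $\Gamma_0\subset\mathbf H$ be the lattice $\{U\in\mathbf Z[i]^m,\ \Im W\in\mathbf Z\}$ and let $\Gamma_j=\delta^{-j}\Gamma_0$.

{\em Claim}: One can fix $L$, $N_1$ and constants $C_i$ so that, whenever $\|E\|_{j-1}\le L^{-2sj}$, there are $f_\nu,g_\nu$ $(\nu\le N_1)$ with $\|E-\sum f_\nu\bar g_\nu\|_j\le\frac12L^{-2s(j+1)}$, each of the form
$$
  L^{-sj}\sum_{a\in\Gamma_j}h_a\circ X_{a,j},\qquad
  h_a\in\mathcal O(\{\sigma<7\}),\quad |h_a|\le C_i(1+|X|)^{-i}\ \text{ for all } i.   \eqno(1)
$$

By scaling we may take $j=0$. Choose $\chi\in\cC_c^\infty$ with $\sum_{a\in\Gamma_0}\chi\circ\tau_a=1$ on $\{|\sigma|\le2\}$. Let $\Pi_a$ be the Taylor polynomial of degree $<r$ of $E\circ\tau_a^{-1}$ at $0$; its coefficients are bounded. The $r$th derivatives of $E\circ\tau_a^{-1}$ are $O(L^{-r})$ for $|X|<L$, so
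$$
  \Big\|E-\sum_a(\chi\Pi_a)\circ\tau_a\Big\|_0\le CL^{-r}
$$
with $C$ independent of $L$. Fix $L$ so that the right hand side is at most $\frac14L^{-2s}$.

The function $\psi=\exp(-\sqrt{8-W})$ has no zeros on $\{\sigma<7\}$ and is rapidly decreasing there with all derivatives. Put $\Phi=(\psi,\psi X)$. Any $\chi'\in\cC_c^\infty$ equals $|\psi|^2H\circ\Phi$ on this set, where $H(v_0,v)=\chi'(v/v_0)|v_0|^{-2}\omega(v_0)$ and $\omega\in\cC_c^\infty(\C\setminus0)$ is a suitable cutoff. Approximate $H$ by a real-variable polynomial, with $r$ derivatives, on a ball containing the range of $\Phi$. This approximates $\chi'$ by a finite sum $\sum F\overline G$ of rapidly decreasing holomorphic $F,G$, in any prescribed polynomially weighted $\cC^r$ norm.

Apply this to the products of $\chi$ with the monomials of degree $<r$, so accurately that the sum of the errors over $\Gamma_0$ has norm at most $\frac18L^{-2s}$. Next divide $\Gamma_0$ into finitely many classes such that $|\tau_a(a')|$ is large for distinct points of one class. For each class, monomial and pair $(F,G)$ set $f=\sum c_aF\circ\tau_a$ and $g=\sum G\circ\tau_a$, where $a$ runs over the class and $c_a$ is the coefficient of the monomial in $\Pi_a$. By rapid decrease, the terms with $a\ne a'$ in $\sum f\bar g$ have total norm at most $\frac18L^{-2s}$ if the separation is large enough. This proves the claim.

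We now construct $E_j$ with $\|E_j\|_j\le L^{-2s(j+1)}$, starting from a small multiple $E_0$ of $\Xi$. The claim, applied to $E_{j-1}$, gives $f_{j\nu}=\sum_af_{j\nu a}$ and $g_{j\nu}=\sum_ag_{j\nu a}$ as in (1). Let $Q$ be a large integer. Let $g^<_{j\nu}$ be the sum of the $g_{j'\nu}$ with $j'<j$ and $j'\equiv j$ modulo $Q$, and define $f^<_{j\nu}$ likewise. Let $T_a$ denote the Taylor polynomial at $a$ of weighted degree $\le s$ in the coordinates $\tau_a$, where $W$ has weight $2$ and $U$ has weight $1$. Set
$$
 R_j=\sum_{\nu,a}\Big(f_{j\nu a}\,\overline{(g^<_{j\nu}-T_ag^<_{j\nu})}
      +(f^<_{j\nu}-T_af^<_{j\nu})\,\overline{g_{j\nu a}}\Big).
$$
Since $|g_{j'\nu}|\le CL^{-sj'}$ on $\{L^{2j'}\sigma<7\}$, Cauchy's estimates give
$$
  |g_{j'\nu}-T_ag_{j'\nu}|\le CL^{-sj'}L^{-(s+1)(j-j')}(1+|X_{a,j}|)^{s+1}
$$
on $\{L^{2j}\sigma<7\}$, and the same holds for $f_{j'\nu}$. By (1) and Cauchy's estimates again, $\|R_j\|_j\le CL^{-2sj-Q}$ with $C$ independent of $Q$. For large $Q$ we may therefore take $E_j=E_{j-1}-\sum_\nu f_{j\nu}\bar g_{j\nu}-R_j$.

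The $\ell$-jets of $E_j$ on $\mathbf H$ tend to zero. Hence $E_0$ agrees to order $\ell$ on $\mathbf H$ with
$$
  \sum_{\nu}\sum_{c=1}^{Q}\Big(\sum_{j\equiv c}f_{j\nu}\Big)\overline{\Big(\sum_{j\equiv c}g_{j\nu}\Big)}
  -\sum_{j,\nu,a}\Big(f_{j\nu a}\overline{T_ag^<_{j\nu}}+T_af^<_{j\nu}\,\overline{g_{j\nu a}}\Big).
$$
As polynomials in $X$, the $T_af^<_{j\nu}$ and $T_ag^<_{j\nu}$ have degree $\le s$ and coefficients $O(j(1+|a|)^s)$. Collecting monomials turns the last sum into $\sum_{|\alpha|\le s}(h_\alpha\overline X{}^\alpha+X^\alpha\overline{h'_\alpha})$ with holomorphic $h_\alpha,h'_\alpha$. All series converge with $\ell$ derivatives and polynomial bounds, because $\sum jL^{(2\ell-s)j}<\infty$.
\end{proof}

\section{Coordinates along a stratum}
From now on $\Omega$ and $K$ are as in theorem 1.3, $M=b\Omega$, and $\rho$ is the signed distance to $M$. Let the integer $m_0\ge4$ bound the orders of contact of $M$ with complex curves near $K$ (see [6]). Put $\mu=1/m_0$ and $\eta_0=1/(4\,m_0!)$.

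We use coordinates $Z=(w,u,v,\zeta)$ on $\C^n$, where $w\in\C$, $v=x+iy\in\C^l$, and any of the groups $u,v,\zeta$ may be empty. The variables $w,u,v_i,\zeta$ have weights
$$
   1,\quad 1/2,\quad 1/m_i,\quad 1/2-\eta_0,
$$
where the $m_i$ are even integers with $4\le m_i\le m_0$. Denote the weight of $Z_i$ by $\mu_i$. Put $\|Z\|=\max|Z_i|^{1/\mu_i}$, $\delta_\lambda Z=(\lambda^{\mu_i}Z_i)$ and
$$
  \tau_a(Z)=\big(w-w_a+2\langle u-u_a,u_a\rangle,\ u-u_a,\ v-v_a,\ \zeta-\zeta_a\big).
$$

\begin{proposition}
Assume $\dim K>0$. There are a nonempty compact subanalytic set $K_0\subset K$ with $\dim K_0<\dim K$, and constants $c_1,c_2\ge1$, with the following property. Let $p_0\in K\setminus K_0$, $A=c_1\dist(p_0,K_0)^{-c_2}$, $\cB=B(p_0,1/A)$ and $S=K\cap\cB$. Then $A\ge2$, and there are weights as above and, for each $p\in S$, a holomorphic polynomial map $Z_p$ of degree $\le2m_0$ with coefficients at most $A$ and $Z_p(p)=0$, such that the following hold on $\cB$ for $p,q\in S$.
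\begin{itemize}
\item[(i)] $|z-z'|\le A|Z_p(z)-Z_p(z')|$.
\item[(ii)] $\big|\rho-\Re w_p-|u_p|^2-P_p(y_p)\big|\le A\|Z_p\|^{1+\eta_0}$, where $P_p$ is a weighted homogeneous polynomial with $\sum y_i^{m_i}\le P_p(y)\le A\sum y_i^{m_i}$.
\item[(iii)] On $S$, $(y_p,\zeta_p)$ equals a smooth map $\Theta_p$ on $\cB$ with $|\Theta_p|\le A\|Z_p\|^{1/2}$ and $\|\Theta_p\|_{\cC^m}\le A^{C_m}$ for all $m$, where $C_m$ is independent of $p_0$ and $p$.
\item[(iv)] The $i$th component of $Z_q-\tau_{Z_p(q)}\circ Z_p$ is at most $A(\|Z_p\|+\|Z_p(q)\|)^{\mu_i+\eta_0}$ in modulus. Each of $\|Z_p(z)\|$, $\|Z_q(z)\|$, $\|Z_p(q)\|$ is at most $A$ times the sum of the other two.
\end{itemize}
The constant $c_1$ may be increased.
\end{proposition}

\begin{proof}
We call globally subanalytic sets and maps {\it definable} and use three facts from [9]. Definable families of nonempty sets have definable selections. A definable map is real analytic off a definable set of smaller dimension. A definable function of one variable grows at most like a power.

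Let $\cL$ be the complex Hessian of $\rho$, and let $\cN\subset T^\C M$ be the null space of the Levi form. After removing a definable set of smaller dimension, $K$ is a finite union of real analytic manifolds $S$ on each of which $\cN$ and $\cF=TS\cap\cN$ have constant rank. In steps 1--4 we work locally near the points of a dense open subset of $S$.

Extend the Levi form to a real analytic Hermitian form $\Lambda\ge0$ on $\C^n$, defined near $K$, by projecting points to $M$ and vectors to $T^\C M$. Then
$$
   \cL(V,\overline V)=\Lambda(V,\overline V)+2\Re\big(\partial\rho(V)\overline{\alpha(V)}\big)+\rho\,\Lambda'(V,\overline V) \eqno(2)
$$
with real analytic forms $\alpha,\Lambda'$. This gives the following {\em scaling principle}: if holomorphic maps $\gamma_\lambda$ converge to a constant in $K$ and $\lambda\,\rho\circ\gamma_\lambda$ converges in $\cC^2$, then the limit is plurisubharmonic. Indeed, the contribution of the last two terms of (2) tends to zero.

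\smallskip
{\em Step 1: $\cF$ is integrable} (compare [7]). Let $\omega=dd^c\rho|_M$. Let $V,V',V''$ be real sections of $T^\C M$, with $V,V'\in\cF$ along $S$. Their brackets with $V$ or $V'$ lie in $T^\C M$ along $S$. The functions $\omega(V,V'')$ and $\omega(V',V'')$ vanish on $S$. By the Schwarz inequality for the Levi form, $\omega(V,V')$ vanishes there to second order. So $d\omega(V,V',V'')=0$ reduces on $S$ to $\omega([V,V'],V'')=0$, which means that $[V,V']\in\cF$.

\smallskip
{\em Step 2: a convex model along the leaves.}
Parametrize $S$ by $\Gamma(t,x)$, $x\in\mathbf R^l$, so that the leaves of $\cF$ are $t=\mathrm{const}$. Extend $\Gamma$ holomorphically to $v=x+iy$ and put $\Psi(t,x,y)=\rho(\Gamma(t,x+iy))$. Since $\cF\subset\cN$, we have $\Psi=O(|y|^3)$. Given weights for the $y_i$, the {\it order} of an analytic function of $(t,x,y)$ is the least weight of a monomial $y^\alpha$ whose coefficient does not vanish identically. We claim that, for suitable coordinates $x$ and weights $1/m_i$ as above,
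$$
    \Psi=P(t,x;y)+(\text{order}>1),   \eqno(3)
$$
where $P$ has weight $1$ in $y$ and is positive for $y\ne0$.

Suppose that $x=(x',x'')$ and that weights have been assigned to $y'$. Suppose also that, when $y''$ is given a common weight not exceeding any of these, (3) holds with $P$ depending on $y'$ only and positive for $y'\ne0$. This is true initially, with $x'$ empty and weight $1/2$. By finite type, $\Psi$ contains a monomial in $y''$ alone. Lower the weight of $y''$ to the first value $1/m$ at which a monomial involving $y''$ has weight $1$. Let $P$ be the new part of weight $1$.

The scaling principle, applied to $\Gamma(t,x+\delta_{1/\lambda}v)$, shows that $P$ is convex in $y$. It has no linear terms, so $P\ge0$. The zero set $\cF'$ of such a polynomial is a linear subspace, and $P$ is invariant under translations by $\cF'$. This subspace is invariant under the dilations, and $P(y',0)>0$ for $y'\ne0$. So it lies in the $y''$-space. Generically it is a proper subspace of constant dimension, because $P$ involves $y''$. Hence $P(0,y'')\not\equiv0$, and $m$ is an even integer with $4\le m\le m_0$.

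We show that the distribution $\cF'$ is integrable. Extend two real analytic sections of $\cF'$ to holomorphic vector fields $V,V'$ in the variables $v$. Since $P$ is constant along $\cF'$, the functions $V\Psi$ and $V'\Psi$ have order $>1-1/m$. Consequently $\overline VV\Psi$ and $\overline V{}'V'\Psi$ have order $>1-2/m$. Fix $(t,x)$, put $e=[V,V'](t,x)$, and restrict to the line $y=\varepsilon e$ in the $y''$-space. There $\Psi$, $V\Psi$ and $V'\Psi$ are $O(\varepsilon^m)$. By (2), $\Lambda(V,\overline V)$ and $\Lambda(V',\overline V{}')$ are $O(\varepsilon^{m-1})$. They are nonnegative and $m$ is even, so they are in fact $O(\varepsilon^m)$. The Schwarz inequality and (2) now show that $\overline VV'\Psi$ and $\overline V{}'V\Psi$ are $O(\varepsilon^m)$. Consider the identity
$$
  [V,V']\Psi=(V+\overline V)V'\Psi-(V'+\overline V{}')V\Psi-\overline VV'\Psi+\overline V{}'V\Psi .
$$
The real fields $V+\overline V$ and $V'+\overline V{}'$ do not lower the order, since their $y$-components are $O(|y|)$ and involve only $\partial/\partial y''$, which has the least weight. So the right hand side is $O(\varepsilon^m)$ on our line. The left hand side is $-\frac i2m\varepsilon^{m-1}P(e)+O(\varepsilon^m)$. Thus $P(e)=0$, that is, $e\in\cF'$.

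By the Frobenius theorem we can change $x''$, keeping $t$ and $x'$, so that $\cF'$ is spanned by coordinate fields. This changes $y''$ linearly up to terms of higher order, so it preserves (3). Move the coordinates transverse to $\cF'$ into the group $x'$ and repeat. This proves the claim.

In particular $\Psi$ is comparable to $\sum y_i^{m_i}$. It follows that $\cF$ is generically totally real. Otherwise $\Gamma(t,\cdot)$ would have a fibre of positive dimension through a real point, and $\Psi$ would vanish at nonreal points of this fibre.

\smallskip
{\em Step 3: the transverse directions.}
Choose definable analytic vector fields $N_0,N_j$ along $S$ which form a basis of $\C^n$ modulo $\cF+i\cF$, with $\partial\rho(N_0)=1/2$ and $N_j\in T^\C M$. We take some of the $N_j$ orthonormal for the Levi form, and the others spanning $\cN$ modulo $\cF+i\cF$. Let $\xi=(u,\zeta)$ be the corresponding variables. Let $b(t,x;\xi)$ be the holomorphic Hessian $\sum\rho_{z_iz_j}\,dz_i\,dz_j$ evaluated on $\sum\xi_jN_j$. Extending all coefficients holomorphically from $x$ to $v$, put
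$$
  \Phi_t(w,\xi,v)=\Gamma(t,v)+\sum\xi_jN_j(t,v)+\big(w-b(t,v;\xi)\big)N_0(t,v).
$$
This is a local biholomorphism, and
$$
 \rho\circ\Phi_t=\Re w+|u|^2+\Psi+2\Re\sum\beta_j\xi_j
   +O\big((|w|+|\xi|^2)(|w|+|\xi|+|y|)\big),   \eqno(4)
$$
where $\beta_j(t,x,y)=\partial\rho(N_j)$. Both $\beta_j$ and $\partial\beta_j/\partial\bar v_i=\cL(N_j,\overline{\partial\Gamma/\partial v_i})$ vanish for $y=0$. Hence $\beta_j=O(|y|^2)$.

Suppose that $\beta_j$ has order $c\le1/2$, with leading part $\beta^0(y)\not\equiv0$ at $(t,x)$. Apply the scaling principle to $\Phi_t(0,\lambda^{c-1}\xi_0e_j,x+\delta_{1/\lambda}v)$. It shows that $P+2\Re(\xi_0\beta^0)$ is convex for every $\xi_0\in\C$. So $\beta^0$ is linear, a contradiction. Thus $\beta_j$ has order at least $1/2+1/m_0!$. For $p=\Gamma(t,x)$ put $Z_p=\Phi_t^{-1}-(0,0,x)$. Then (3) and (4) give the first inequality in (ii), with locally uniform constants.

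\smallskip
{\em Step 4: changing the centre.}
Let $q=\Gamma(t_1,x_1)$. The values at $q$ of $w_p,u_p,y_p,\zeta_p$ vanish when $t_1=t$. The differential of $(w_p,u_p)$ on $T_pS$ has kernel $\cF_p$. Hence on $S$ the components of $t_1-t$, $y_p$ and $\zeta_p$ are linear combinations, with analytic coefficients, of the real and imaginary parts of $w_p$ and $u_p$. In particular, all three are $O(\|Z_p(q)\|^{1/2})$.

Put $a=Z_p(q)$, let $\delta\ge\|a\|$ be small, and work on the polydisc $\|Z_p\|<2\delta$. The derivative of $\Phi_{t_1}^{-1}-\Phi_t^{-1}$ is $O(|t_1-t|)$, so
$$
   Z_q=Z_p-a+O(|t_1-t|\,|z-q|)=Z_p-a+O(\delta^{1/2+\mu}).
$$
This is the estimate in (iv) for every component but $w$. By (ii) at $p$ and $q$ we have $|\Re w_q|\le C\delta+C|w_q|^{1+\eta_0}$, so $w_q$ omits a ray $[C'\delta,\infty)$. As $w_q(q)=0$, the Schwarz lemma gives $w_q=O(\delta)$ for $\|Z_p\|<3\delta/2$. Now compare (ii) at $p$ and at $q$, using $\Re w_a+|u_a|^2=O(\delta^{1+\eta_0})$. We find that the $w$-component of $Z_q-\tau_a\circ Z_p$ has real part $O(\delta^{1+\eta_0})$. It vanishes at $q$, so the Borel--Carath\'eodory inequality bounds it by $O(\delta^{1+\eta_0})$ for $\|Z_p\|\le\delta$. The last assertion of (iv) follows on a small ball, because it holds for $\|Z\|,\|\tau_aZ\|,\|a\|$ with an absolute constant.

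\smallskip
{\em Step 5: polynomial bounds.}
Let $\cF^{(m)}$ be spanned by the $\partial/\partial x_i$ with $m_i\ge m$. Since $\Psi$ is comparable to $\sum y_i^{m_i}$, this space consists of the velocities of those analytic curves in a leaf whose complexification has contact of order $\ge m$ with $M$. This is a condition on finite jets, so $\cF^{(m)}$ is generically definable. Order the $m_i$ increasingly and choose a definable analytic frame $V_i\in\cF^{(m_i)}$ of $\cF$. In the definition of $Z_p$, parametrize the leaf through $p$ by
$$
  x\mapsto\exp(x_lV_l)\circ\dots\circ\exp(x_1V_1)(p).
$$
In the coordinates of step 2, the $i$th component of this map depends only on the $x_j$ with $m_j\le m_i$. So $w_p,u_p,\zeta_p$ are unchanged. The coordinate $v_p$ undergoes a real analytic change consisting of a weight preserving linear map, analytic in $p$, and terms of higher weight. The conclusions of steps 3 and 4 persist. They also persist when $Z_p$ is replaced by its Taylor polynomial of degree $2m_0$ at $p$, since the error is $O(\|Z_p\|^2)$. Now $Z_p$ and $P_p$ depend definably on $p$. Rescaling the $V_i$ definably, we arrange that $P_p\ge\sum y_i^{m_i}$.

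Truncating the coefficients in the first paragraph of step 4 gives a real polynomial map $\Theta_p^0$ of bounded degree. It satisfies $\Theta_p^0=O(\|Z_p\|^{1/2})$, and $(y_p,\zeta_p)-\Theta_p^0=O(|z-p|^{m_0})$ on $S$. Let $\pi$ be the nearest point projection to $S$ and put
$$
  \Theta_p=\Theta_p^0+((y_p,\zeta_p)-\Theta^0_p)\circ\pi .
$$

Let $A_0(p_0)$ be the infimum of the numbers $A\ge2$ with the following properties. The map $\pi$ is analytic on $B(p_0,2/A)$, where $K$ coincides with $S$; the coefficients of $Z_p$ and of some choice of $\Theta^0_p$ are at most $A$; and all the inequalities above, except those for $\|\Theta_p\|_{\cC^m}$, hold on $B(p_0,1/A)$ with constant $A$. The function $A_0$ is definable, and it is locally bounded off a compact definable set $K_0$ of smaller dimension, which we may take nonempty. The supremum of $A_0$ over $\{\dist(\cdot,K_0)\ge\delta\}$ is finite and definable in $\delta$, so it is bounded by a power of $1/\delta$. The same argument bounds each derivative of $\pi$, and this completes (iii).
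\end{proof}

\section{Localized holomorphic functions}
Fix a ball $\cB$ as in proposition 3.1 and put $S'=K\cap\frac12\cB$. We write $\phi\lesssim\psi$ if $\phi\le A^C\psi$, with $C$ independent of $\cB$, of the points involved and of the parameter $\lambda$. We always assume $\lambda\ge A^B$, where $B$ is large and independent of $\cB$. Any fixed power of $A$ is then smaller than any fixed positive power of $\lambda$. A constant is {\it absolute} if it depends only on $n$ and $m_0$.

Put $\eta=\eta_0/20$ and $Z_p^\lambda=\delta_\lambda Z_p=(Y_p^\lambda,\zeta_p^\lambda)$, where $Y=(w,u,v)$. Let $p,q\in S'$. If $\|Z^\lambda_p(z)\|$ and $\|Z_p^\lambda(q)\|$ are at most $\lambda^{5\eta}$, proposition 3.1 gives
$$
\begin{gathered}
  \lambda\rho=\Re w_p^\lambda+|u_p^\lambda|^2+P_p(y_p^\lambda)+O(\lambda^{-\eta}),\qquad
  (y_p^\lambda,\zeta_p^\lambda)(q)=O(\lambda^{-\eta}),\\
  Z_q^\lambda=\tau_{Z_p^\lambda(q)}\circ Z_p^\lambda+O(\lambda^{-\eta}),
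\end{gathered}  \eqno(5)
$$
with absolute constants. Define the boxes
$$
  \Delta_q=\{\|Z_q^\lambda\|<1/A\},\qquad \Delta_q^*=\{\|Z_q^\lambda\|<2/A\}.
$$
On $\Delta_q^*$ we have $\lambda|\rho|\le C_0:=2n+2$. Given $r$, let $\|E\|_q$ be the $\cC^r$ norm of $E$ on $\Delta_q$ in the coordinates $Z_q^\lambda$. For holomorphic $E$ we have $\|E\|_q\lesssim\sup_{\Delta_q^*}|E|$.

Let $C_1=5C_0+n+2$ and
$$
   \cU=\{\Re w+|u|^2+|y|^2<C_1\}.
$$
By (5), $Y_p^\lambda$ maps $\{\lambda\rho<5C_0,\ \|Z_p^\lambda\|\le\lambda^{5\eta}\}$ into $\cU$.

\begin{lemma}
There is $\epsilon\in(0,\mu/2)$ such that for every $b>0$ there are $b',b''$, independent of $r$ and $\cB$, with the following property for large $B$. Let $p\in S'$. Let $h$ be holomorphic on $\cU$, with $|h|\le\lambda$ everywhere and $|h|\le\lambda^{-b'}$ where $\|Y\|\ge\lambda^\eta$. Then there is a smooth function $H$ on $\{\lambda\rho<2C_0\}$, supported in $B(p,\lambda^{-\epsilon})$, such that:
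\begin{itemize}
\item[(a)] $\|H\|_{\cC^m(\overline\Omega)}\le C_m\lambda^{b''+m}$ and $\|\bar\partial H\|_{\cC^m(\overline\Omega)}\le C_m\lambda^{-m}$ for all $m$, with $C_m$ independent of $\cB$, $p$, $h$ and $\lambda$;
\item[(b)] $\|H-h\circ Y_p^\lambda\|_q\le\lambda^{-b}$ if $q\in S'$ and $\|Z_p^\lambda(q)\|\le\lambda^{2\eta}$, and $\|H\|_q\le\lambda^{-b}$ for all other $q\in S'$.
\end{itemize}
\end{lemma}

\begin{proof}
Points of finite type have plurisubharmonic peak functions with H\"older bounds ([15], Theorem 3.1 of the arXiv version; the real analytic case goes back to [8]). That is, there are $r_0,\alpha\in(0,1)$ such that for each $p\in K$ there is a plurisubharmonic function $\psi_p$ on $\Omega\cap B(p,2r_0)$ with
$$
   -C|z-p|^\alpha\le\psi_p(z)\le-c|z-p|^{1/\alpha}.
$$
Put $\gamma=\alpha\mu/2$ and $\epsilon=\alpha\gamma/2$. Let $\mathbf n$ be the outer unit normal at $p$. If $r_0$ is small, the pseudoconvex open set
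$$
  D=(\Omega+4C_0\mathbf n/\lambda)\cap B(p,r_0)
$$
contains $\{\lambda\rho<3C_0\}\cap B(p,r_0)$ and lies in $\{\lambda\rho<5C_0\}$. On $D$ let $\psi(z)=\lambda^\gamma\psi_p(z-4C_0\mathbf n/\lambda)$. Then $\psi\le0$ everywhere, $\psi\ge-C$ for $|z-p|\le\lambda^{-\mu/2}$, and $\psi\le-c\lambda^{\gamma/2}$ for $|z-p|\ge\lambda^{-\epsilon}/4$.

Let $\vartheta$ be a cutoff function on $\cB$ which equals $1$ for $\|Z_p^\lambda\|\le\lambda^\eta$ and $0$ for $\|Z_p^\lambda\|\ge2\lambda^\eta$, with $|d\vartheta|\le\lambda^2$. Write $h$ for $h\circ Y_p^\lambda$. By H\"ormander's theorem [14] there is a holomorphic function $H_0$ on $D$ with
$$
  \int_D|H_0-\vartheta h|^2e^{-2\varphi}\le C\int_D|h\,\bar\partial\vartheta|^2e^{-2\varphi},
  \qquad \varphi=\psi+J\log(1+|\zeta_p^\lambda|^2).
$$
On the support of $d\vartheta$ we have $\psi\ge-C$, and either $\|Y_p^\lambda\|\ge\lambda^\eta$ or $|\zeta_p^\lambda|\ge\lambda^{\eta\mu}$. So the right hand side is below any given power of $1/\lambda$ once $J$ and $b'$ are large.

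Let $\mathcal E$ be the union of the boxes $\Delta_q^*$, $q\in S'$. By (iv) and (5), $\zeta_p^\lambda$ is bounded on $\mathcal E\cap\{\|Z_p^\lambda\|\le\lambda^{4\eta}\}$. On all of $D$ we have $|\zeta_p^\lambda|\le\lambda$. The mean value inequality on balls of radius $\lambda^{-2}$ therefore gives
$$
   |H_0-h|\le\lambda^{-b-2}\quad\text{on }\ \mathcal E\cap\{\|Z_p\|\le\lambda^{-1+4\eta}\}. \eqno(6)
$$
It also gives $|H_0|\le\lambda^{C}$ on $\{\lambda\rho<2C_0\}\cap B(p,r_0/2)$, with an additional factor $\exp(-c\lambda^{\gamma/2})$ where $|z-p|\ge\lambda^{-\epsilon}/3$. Here $C$ depends only on $b$.

It remains to control the part of $\mathcal E$ at intermediate distances. We do this by multiplying with functions of lower frequency. Put $\lambda_i=\lambda^{(1-3\eta)^i}$. Let $h^*$ equal $h$ where $\|Z_p\|\le\lambda^{-1+\eta}$, and $0$ elsewhere. We construct $H_1,H_2,\dots$ such that
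$$
   |H_0\cdots H_i-h^*|\le C\lambda^{-b-2}\quad\text{on }\ \mathcal E\cap\{\|Z_p\|\le\lambda_i^{-1+4\eta}\}. \eqno(7)
$$
For $i=0$ this follows from (6). Suppose that it holds for $i-1$ and that $|H_0\cdots H_{i-1}|\le\lambda^{C'}$. On $\cU$ the function
$$
  \theta=(1+C_1)\big/\big(1+C_1-w+\tfrac12\textstyle\sum v_j^2\big)
$$
satisfies $\theta(0)=1$ and $|\theta|\le C/(1+|Y|)$. Hence $h_i=1-(1-\theta^e)^e$ is bounded, equals $1+O(|Y|^e)$ near $0$, and is $O(|Y|^{-e})$ at infinity. Take $e$ large, and apply the construction above to $h_i$, at frequency $\lambda_i$ and with accuracy $\lambda^{-b-2-C'}$. The boxes and domains only grow when the frequency decreases. So on $\mathcal E$ the resulting function $H_i$ has the following properties:
\begin{itemize}
\item it is $1+O(\lambda^{-b-2-C'})$ for $\|Z_p\|\le\lambda^{-1+\eta}$, since there $\|Z_p^{\lambda_i}\|\le\lambda^{-2\eta}$;
\item it is bounded for $\|Z_p\|\le\lambda_i^{-1+4\eta}$;
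\item it is $O(\lambda^{-b-2-C'})$ for $\lambda_i^{-1+\eta}\le\|Z_p\|\le\lambda_i^{-1+4\eta}$.
\end{itemize}
Since $\lambda_i^{-1+\eta}\le\lambda_{i-1}^{-1+4\eta}$, this proves (7).

After a number of steps depending only on $\eta$ and $\epsilon$ we have $\lambda_i^{-1+4\eta}\ge\lambda^{-\epsilon/2}$. Then (7) holds on $\mathcal E\cap B(p,2\lambda^{-\epsilon})$. Multiply $H_0\cdots H_i$ by a standard cutoff which equals $1$ on $B(p,\lambda^{-\epsilon}/2)$ and is supported in $B(p,\lambda^{-\epsilon})$. Where this cutoff is not $1$, the product is smaller than every power of $1/\lambda$. Cauchy's estimates on balls of radius $1/\lambda$ give (a), and on the boxes they give (b).
\end{proof}

\section{Proof of theorem 1.3}
Fix $k$ and assume $\dim K>0$. We choose the parameters in the following order. Put $b_0=8n+k+1$, and let $b',b''$ be given by lemma 4.1 for $b=3b_0$. Put
$$
  s_0=4n+k+2,\quad s=s_0+b''+b_0+k+1,\quad r=\lceil 6sm_0\rceil,\quad \kappa=\frac{\eta}{3s},
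$$
and $\lambda_j=2^{(1-\kappa)^{-j}}$, so that $\lambda_{j-1}=\lambda_j^{1-\kappa}$. The number $B$ is chosen last.

A {\it packet of level $j$} is a smooth function $f$ on $\{\lambda_j\rho<2C_0\}$, supported in a ball of radius $\lambda_j^{-\epsilon}$ centred in $K$, such that
$$
  \|f\|_{\cC^m(\overline\Omega)}\le C_m\lambda_j^{m-s_0},\qquad
  \|\bar\partial f\|_{\cC^m(\overline\Omega)}\le C_m\lambda_j^{-m}\qquad(m=0,1,\dots). \eqno(8)
$$
The constants $C_m$ will not depend on $j$ or $\cB$.

For a ball $\cB$ and $\lambda=\lambda_j\ge A^B$, let $[E]_q$ be the infimum of $\|E'\|_q$ over all $E'$ which have the same $k$-jet as $E$ along $S\cap\Delta_q$. Put $[E]_j=\sup_{q\in S'}[E]_q$.

\begin{lemma}
There is $N$ with the following property for large $B$. Let $\lambda_{j-1}\ge A^B$ and $\varrho+2\lambda_j^{-\epsilon}<1/(2A)$. Let $E$ be of class $\cC^r$, supported in $B(p_0,\varrho)$, with $[E]_{j-1}\le\lambda_{j-1}^{-2s}$. Then there are $f_\nu,g_\nu$ $(\nu\le N)$, supported in $B(p_0,\varrho+2\lambda_j^{-\epsilon})$, with
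$$
  \Big[E-\sum f_\nu\bar g_\nu\Big]_j\le\lambda_j^{-2s}.
$$
Each of them is a sum of packets of level $j$ whose centres are $\lambda_j^{-2}$-separated. The packets forming the $g_\nu$ do not depend on $E$.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_j$ and $T=\lambda^{\kappa\mu/2}$. Let $\hat Z_a=(\hat Y_a,\hat\zeta_a)$ be obtained from $Z_a^\lambda$ by dividing $w$ by $T$ and the other coordinates by $\sqrt T$. This scaling is compatible with the maps $\tau$. So on bounded sets the transition maps between the charts $\hat Z_a$ are, by (5), holomorphic and within $O(\lambda^{-\eta})$ of maps $\tau$.

{\em A partition of unity.}
Choose a maximal set of points $a\in K\cap B(p_0,\varrho+\lambda^{-\epsilon})$ with $|\hat Z_a(a')|\ge1$ for all $a\ne a'$. These points are $\lambda^{-2}$-separated. Every $q$ in this part of $K$ satisfies $|\hat Z_a(q)|\le C_2$ for some $a$, with $C_2$ absolute. For an absolute constant $C_3$, to be taken large, we say that $a$ is {\it near} $q\in S'$ if $|\hat Z_a(q)|\le C_3$. The form of the transition maps shows that the images under $\hat Z_a$ of the points near $q$ are bounded and uniformly separated. Hence the points $a$ can be divided into an absolute number of classes so that each $q\in S'$ is near at most one point of each class.

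Let $\chi\in\cC^\infty_c$ equal $1$ for $|Z|\le C_2+1$. Order the points $a$ and put
$$
  \chi_a=\chi(\hat Z_a)\prod_{a'<a}(1-\chi(\hat Z_{a'})).
$$
As functions of $\hat Z_a$, the $\chi_a$ form a bounded subset of $\cC_c^\infty$. On every box $\Delta_q$, $q\in S'$, we have $E=\sum\chi_aE$, and only points near $q$ contribute.

{\em Taylor expansions.}
On the box of level $j-1$ at $a$, choose $E_a$ with the same $k$-jet as $E$ along $S$ and with $\cC^r$ norm at most $2\lambda_{j-1}^{-2s}$. Let $\Pi_a$ be its Taylor polynomial of degree $<r$ in $Z_a^{\lambda_{j-1}}$. If $a$ is near $q$, these coordinates are holomorphic and $O(1/T)$ on $\Delta_q^*$. Hence
$$
   \Big[E-\sum\chi_a\Pi_a\Big]_j\lesssim T^{-r}\lambda_{j-1}^{-2s}.  \eqno(9)
$$
As a real-variable polynomial in $\hat Z_a$, $\Pi_a$ has coefficients $O(\lambda_{j-1}^{-2s})$. Expand the product of $\chi_a$ with each monomial of degree $<r$ to order $k$ in $\hat\zeta_a$. We obtain terms
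$$
    \Xi(\hat Y_a)\,\hat\zeta_a^{\alpha}\,\overline{\hat\zeta_a^{\alpha'}},\qquad |\alpha|+|\alpha'|\le k, \eqno(10)
$$
where the $\Xi$ lie in a bounded subset of $\cC_c^\infty$ and do not depend on $E$. Each term of the remainder contains $k+1$ factors from $\hat\zeta_a$ and its conjugate.

If $a$ is near $q$, then $\zeta_a^\lambda=\zeta_q^\lambda+O(\lambda^{-\eta})$ on $\Delta_q^*$ by (5). By (iii), $\zeta_q^\lambda$ agrees on $S$ with components of $\lambda^{1/2-\eta_0}\Theta_q$. The Taylor series of $\Theta_q$ in $Z_q$ has no terms of weight $<1/2$, so $\|\lambda^{1/2-\eta_0}\Theta_q\|_q\lesssim\lambda^{-\eta_0}$. Thus each of the $k+1$ factors is the sum of a function vanishing on $S$ and a function of norm $\lesssim\lambda^{-\eta}$. The remainder therefore has seminorm $[\,\cdot\,]_q\lesssim\lambda^{-\eta}$.

{\em The model functions.}
In terms of $Y_a^\lambda=(w,u,v)$ put
$$
  W=\big(w-\tfrac12\textstyle\sum v_i^2-C_1\big)/T,\qquad U=\big(u/\sqrt T,\ v/\sqrt{2T}\big).
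$$
Then $X=(W,U)$ depends on $\hat Y_a$ through a polynomial automorphism with bounded coefficients, and $\cU$ becomes $\{\sigma<0\}$. If $a$ is near $q$, then $|\sigma|\lesssim1/T$ on $\Delta_q^*$ by (5). Fix $\ell$ with $T^{\ell-r}\ge\lambda^{2b_0+1}$; this does not depend on $\lambda$. Lemma 2.1, applied to $\Xi$, gives functions $F_i,G_i$ with
$$
    \Big\|\Xi-\sum F_i\overline G_i\Big\|_q\lesssim T^{r-\ell}\le\lambda^{-2b_0-1}.
$$

Next we cut off these functions. There is an absolute constant $C_4$, independent of $C_3$, such that $|W|\le C_4$ on $\Delta_q^*$ whenever $\Delta_q$ meets the support of $\Xi(\hat Y_a)$ and $\|Z_a^\lambda(q)\|\le\lambda^{2\eta}$. Put
$$
  \theta=\frac{16C_4}{16C_4-W},\qquad e=\lfloor b_0\log_4\lambda\rfloor,\qquad
  \beta=\sum_{i=e}^{2e}\binom{2e}{i}\theta^i(1-\theta)^{2e-i}.
$$
For $\Re W\le0$ we have $|\theta|\le1$ and $|1-\theta|\le1$. Hence $|\beta|\le(4|\theta|)^e$ and $|1-\beta|\le(4|1-\theta|)^e$. In particular $|\beta|\le\lambda^{b_0}$, and $|1-\beta|\le4\lambda^{-b_0}$ for $|W|\le C_4$. So, if $a$ is near $q$,
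$$
    \Big\|\Xi-\sum(\beta F_i)\overline{(\beta G_i)}\Big\|_q\lesssim\lambda^{-1}. \eqno(11)
$$
On $\cU$ the functions $\beta F_i$ and $\beta G_i$ are $O(\lambda^{b_0})$. They are $O(\lambda^{-2b_0})$ where $|W|\ge2^{11}C_4$, and they are smaller than every power of $1/\lambda$ where $\|Y\|\ge\lambda^\eta$. We take $C_3$ so large that $|W|\ge2^{11}C_4$ on $\Delta_q^*$ whenever $a$ is not near $q$ and $\|Z_a^\lambda(q)\|\le\lambda^{2\eta}$.

{\em The packets.}
Apply lemma 4.1 at $a$ to $\lambda^{-b_0}\beta F_i$ and multiply the result by $\lambda^{b_0}\hat\zeta_a^\alpha$. Call this $\tilde F_a$, and define $\tilde G_a$ in the same way from $G_i$ and $\alpha'$. If $a$ is near $q$, then
$$
  \|\tilde F_a-\beta F_i\hat\zeta_a^\alpha\|_q\lesssim\lambda^{-2b_0},\qquad
  \|\tilde F_a\|_q\lesssim\lambda^{b_0}.
$$
Otherwise $\|\tilde F_a\|_q\lesssim\lambda^{k-2b_0}$. The same holds for $\tilde G_a$.

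Let $\nu$ run over all choices of a class, a monomial of degree $<r$, a pair $(\alpha,\alpha')$ and an index $i$. Their number is independent of $j$ and $\cB$. Put
$$
   f_\nu=\lambda^{s}\sum_ac_a\tilde F_a,\qquad g_\nu=\lambda^{-s}\sum_a\tilde G_a,
$$
where $a$ runs over the class and $c_a=O(\lambda_{j-1}^{-2s})$ is the coefficient of the monomial in $\Pi_a$. By lemma 4.1(a) and the choice of $s$, the summands satisfy (8).

Fix $q\in S'$. The product $f_\nu\bar g_\nu$ has $O(\lambda^{8n})$ terms. All but at most one of them contain a factor whose centre is not near $q$. Their total norm is $\lesssim\lambda^{8n+k-b_0}\lambda_{j-1}^{-2s}=\lambda^{-1}\lambda_{j-1}^{-2s}$. Together with (9)--(11) this gives
$$
  \Big[E-\sum f_\nu\bar g_\nu\Big]_j\lesssim(T^{-r}+\lambda^{-\eta})\lambda_{j-1}^{-2s}
  \le2\lambda^{-3s\kappa}\lambda^{-2s+2s\kappa}=2\lambda^{-s\kappa}\lambda^{-2s}.
$$
For large $B$ the factor $\lambda^{-s\kappa}$ absorbs the implied power of $A$.
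\end{proof}

The next lemma converts a series of products into finitely many products.

\begin{lemma}
For each $j$ let $f_j$ and $g_j$ be sums of $O(\lambda_j^{4n})$ packets of level $j$. For every $R^*\ge k$ there is a finite set $G\subset\cA^k$, depending only on $R^*$ and on the packets of the $g_j$, such that
$$
  \sum_jf_j\bar g_j\in\cV^k(G)+\cC^{R^*}(\overline\Omega).
$$
\end{lemma}

\begin{proof}
Fix an integer $e\ge2R^*/\epsilon$, and an integer $Q$ with $e(1-\kappa)^Q\le1$. By Kohn's theorem [16], the $\bar\partial$-equation on $\Omega$ is solvable with estimates in the Sobolev space of any given order. So by (8) each packet $f_{ja}$, with centre $a$, differs from a function $\hat f_{ja}\in\cA^e$ by an error whose $\cC^e$ norm is smaller than every power of $1/\lambda_j$. The same holds for the packets $g_{ja}$. Let $\hat f_j,\hat g_j$ be the sums of the corrected packets.

We may restrict $j$ to one residue class modulo $Q$. Then $f=\sum\hat f_j$ and $g=\sum\hat g_j$ belong to $\cA^k$. Let $f_j^<,g_j^<$ be their partial sums over the indices less than $j$. We have $\|f_j^<\|_{\cC^e},\|g_j^<\|_{\cC^e}\le C\lambda_j$ by the choice of $Q$. Modulo $\cC^{R^*}(\overline\Omega)$,
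$$
   \sum f_j\bar g_j=f\bar g-\sum_{j,a}\hat f_{ja}\overline{g_j^<}-\sum_{j,a}f_j^<\,\overline{\hat g_{ja}}.
$$
Let $T_{ja}$ be the Taylor polynomial of $g_j^<$ at $a$ of degree $<e$. It is holomorphic and has coefficients $O(\lambda_j)$. Since $f_{ja}$ is supported in $B(a,\lambda_j^{-\epsilon})$,
$$
  \sum_a\big\|\hat f_{ja}\overline{(g_j^<-T_{ja})}\big\|_{\cC^{R^*}}
  \le C\lambda_j^{4n+R^*-s_0+1-\epsilon(e-R^*)}\le C\lambda_j^{-1}.
$$
Moreover $\sum_{j,a}\hat f_{ja}\overline{T_{ja}}=\sum_{|\alpha|<e}h_\alpha\bar z^\alpha$, and $h_\alpha\in\cA^k$ because $4n+1+k-s_0<0$. In the same way, the last sum equals $\sum_{|\alpha|<e}z^\alpha\overline{h'_\alpha}$ modulo $\cC^{R^*}(\overline\Omega)$, with $h'_\alpha\in\cA^k$. So we may take for $G$ the $Q$ functions $g$ and the monomials $z^\alpha$, $|\alpha|<e$.
\end{proof}

\begin{proof}[Proof of theorem 1.3]
We use induction on $\dim K$, for all $k$ at once. Note that $\cV^k(G)$ contains all polynomials in $z,\bar z$ of a given degree when $G$ contains enough monomials. This settles the case of a finite set $K$. Let $\dim K>0$ and let $K_0$ be as in proposition 3.1. We first show that there is $R_1\ge k$ such that, for every $R^*\ge k$, there is a finite set $G\subset\cA^k$ with
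$$
    \cI^{R_1}(K_0)\subset\cV^k(G)+\cI^k(K)+\cC^{R^*}(\overline\Omega). \eqno(12)
$$

If $c_1$ is large, the radius $1/A$ is a Lipschitz function of $p_0$ with small constant. Whitney's construction then gives a family of balls $\cB$, divided into finitely many subfamilies of disjoint balls. It also gives functions $\omega_\cB\in\cC_c^\infty(\frac14\cB)$, with each derivative $\lesssim1$, whose sum is $1$ near $K\setminus K_0$.

Let $\phi\in\cI^{R_1}(K_0)$, extended to $\C^n$; by linearity we may assume that its norm is small. For each $\cB$ let $j_0$ be the first index with $\lambda_{j_0}\ge A^B$, so that $\lambda_{j_0}\le A^{2B}$. By Taylor's formula,
$$
  [\omega_\cB\phi]_{j_0}\lesssim\|\phi\|_{\cC^{R_1}}\dist(p_0,K_0)^{R_1-r}.
$$
If $R_1$ is large, it follows that $[\omega_\cB\phi]_{j_0}\le\lambda_{j_0}^{-2s}$ for all $\cB$. Apply lemma 5.1 successively for $j>j_0$, starting from $\omega_\cB\phi$ and $\varrho=1/(4A)$. The supports stay in $\frac12\cB$, because $\sum_{j>j_0}2\lambda_j^{-\epsilon}<1/(4A)$. The $k$-jet on $S$ of the $j$th error is $\lesssim\lambda_j^{k-2s}$, which tends to zero. Hence
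$$
   \omega_\cB\phi-\sum_{j,\nu}f_{\cB j\nu}\,\bar g_{\cB j\nu}\in\cI^k(K).
$$

Now sum over $\cB$. The series $\sum\omega_\cB\phi$ converges in $\cC^k$, and it differs from $\phi$ by an element of $\cI^k(K)$. Within one subfamily the supports are disjoint, so
$$
  \sum_\cB f_{\cB j\nu}\bar g_{\cB j\nu}
   =\Big(\sum_\cB f_{\cB j\nu}\Big)\overline{\Big(\sum_\cB g_{\cB j\nu}\Big)}.
$$
Each factor on the right is a sum of packets of level $j$ with $\lambda_j^{-2}$-separated centres, so there are $O(\lambda_j^{4n})$ of them. The packets in the second factor do not depend on $\phi$. Lemma 5.2 now gives (12).

By the induction hypothesis there are $R$ and $G'$ with $\cC^R(\overline\Omega)\subset\cV^{R_1}(G')+\cI^{R_1}(K_0)$. Taking $R^*=R+1$ in (12) and enlarging $G$, we get
$$
   \cC^R(\overline\Omega)\subset\cV^k(G)+\cI^k(K)+\cC^{R+1}(\overline\Omega).
$$
Apply the open mapping theorem to the Banach space of all decompositions whose sum lies in $\cC^R(\overline\Omega)$. It shows that the coefficients $f_g,h_g$ and the other two summands can be chosen with norms at most $C\|\phi\|_{\cC^R}$.

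The unit ball of $\cC^{R+1}(\overline\Omega)$ is relatively compact in $\cC^R(\overline\Omega)$. So the third summand lies within $\frac12\|\phi\|_{\cC^R}$, in the $\cC^R$ norm, of a polynomial of fixed degree. Add the corresponding monomials to $G$. Then every $\phi$ lies in $\cV^k(G)+\cI^k(K)$, with bounds, up to an error of half its norm. Iterating and summing the geometric series completes the proof.
\end{proof}

\section{Remarks and open problems}
\begin{remark}
One cannot take $k=\infty$ in corollary 1.4. A smooth transverse CR embedding induces a formal one, and by Theorem 1.2 of [13] most strongly pseudoconvex germs have none. Nor can the hyperquadric in theorem 1.2 be replaced by a sphere. A transverse embedding into a sphere forces strong pseudoconvexity, and by [10] there need not even be a proper holomorphic map into a ball. The part of Problem 2.4 of [13] which concerns spheres is not treated here.
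\end{remark}

\begin{remark}
Finite type cannot be omitted from the local embedding into hyperquadrics. The hypersurface $\Im w=e^{|\zeta|^2}|z|^2$ in $\C^3$ is pseudoconvex. Suppose that it has a transverse $\cC^2$ CR map $F$ into a hyperquadric near $0$, written as $\langle F,F\rangle=0$ in homogeneous coordinates. Put
$$
  T=\partial/\partial\Re w,\qquad L=\partial/\partial z+ie^{|\zeta|^2}\bar z\,T.
$$
On the line $z=w=0$ the maps $F$, $LF$, $TF$ are holomorphic in $\zeta$. Applying $\overline LL$ to $\langle F,F\rangle=0$ gives $\langle LF,LF\rangle=-2ie^{|\zeta|^2}\langle TF,F\rangle$ there, and $\langle TF,F\rangle\ne0$ by transversality. After polarization, all the functions $e^{c\zeta}$ with $c$ in an open set would lie in one finitely generated extension of $\C$. This is impossible, since they generate a field of infinite transcendence degree.
\end{remark}

\begin{problem}
Do theorems 1.2 and 1.3 hold for $\cC^\infty$ pseudoconvex boundaries of finite type? Real analyticity enters our proof through proposition 3.1.
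\end{problem}

\begin{problem}
Can the algebraic model in theorem 1.2 be chosen pseudoconvex, if it is allowed to depend on $\Omega$?
\end{problem}

\begin{problem}
How fast must the dimension $N$ in theorem 1.2 grow with $k$, and does the rate depend on the type of the boundary?
\end{problem}

\end{document}
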